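\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ms}{m(s_i)}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}

\title[Symmetric orbits and the ideals of their closures]{Symmetric orbits on the flag variety and the ideals of their closures}
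\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be one of the symmetric subgroups $GL(p)\times GL(q)$ and $O(n)$ of $GL(n)$. The closure of a $K$-orbit on the flag variety is known to be defined, as a set, by rank conditions. We prove that the corresponding minors generate its ideal, both on the flag variety and in the associated space of matrices. This establishes the radicality conjectured by Wyser and Yong for $GL(p)\times GL(q)$, and the primality conjectured by Marberg and Pawlowski for symmetric matrix Schubert varieties. We deduce that the rank schemes of Riedtmann and Zwara are reduced for all Dynkin quivers of type $D$. Following the treatment of $B_{n-1}$-orbits by Colarusso and Evens, we regard an orbit as a list of Schubert conditions on which the Richardson-Springer monoid acts simultaneously. We show that this action controls the scheme-theoretic intersection of the conditions.
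\end{abstract}

\maketitle

\section{Introduction}

Let $G=GL(n)$ be the complex general linear group, let $B$ be its subgroup of upper triangular matrices, and let $\B_n=G/B$. A Schubert variety in $\B_n$ is defined by rank conditions, and Fulton \cite{Fu} proved that the minors expressing these conditions generate a prime ideal. In this paper, we prove the corresponding statement for orbits of the symmetric subgroups $GL(p)\times GL(q)$ and $O(n)$. For the remaining symmetric subgroup, the symplectic group, Pfaffian generators were found by Marberg and Pawlowski \cite{MP2}. The ideals are therefore now known for all three families.

In more detail, let $n=p+q$, let $K=GL(p)\times GL(q)$, and let $e$ be the projection of $\C^n$ onto the first $p$ coordinates. For a matrix $x$, let $x_j$ be the matrix formed by its first $j$ columns. Given $g\in G$, let $I_g$ be the ideal in the coordinate ring of the space of $n\times n$ matrices generated by the minors which express the conditions
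\begin{equation}\label{eq:WY}
\begin{gathered}
\rk (ex_j)\le \rk (eg_j),\qquad \rk ((1-e)x_j)\le \rk ((1-e)g_j),\\
\rk\,[\,ex_j\mid x_k\,]\le \rk\,[\,eg_j\mid g_k\,]\quad (j<k).
\end{gathered}
\end{equation}
Wyser \cite{Wy} proved that these conditions define the closure of $KgB/B$ as a set. Wyser and Yong \cite{WY} introduced the ideals $I_g$, proved that they are radical for the orbits indexed by non-crossing clans, and conjectured that they are always radical. Our first result confirms this.

\begin{thm}\label{thm:introK}\textup{(Theorem \ref{thm:K} and Corollary \ref{c:WY})}
For every $g\in G$, the ideal $I_g$ is the prime ideal of the closure of $KgB$ in the space of $n\times n$ matrices.
\end{thm}

Next, let $w$ be a symmetric $n\times n$ partial permutation matrix, and let $r_w(j,k)$ be the rank of its upper left $j\times k$ submatrix. The closure $X_w$ of $\{b^{t}wb: b\in B\}$ in the space of symmetric matrices is a \emph{symmetric matrix Schubert variety}. Let $I_w$ be the ideal generated, for all $j$ and $k$, by the minors of size $r_w(j,k)+1$ in the upper left $j\times k$ submatrix of a generic symmetric matrix. Its zero set is $X_w$ \cite{BC}. Marberg and Pawlowski conjectured that $I_w$ is prime, and explained why their method for skew-symmetric matrices does not apply to it \cite{MP2,MP3}.

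\begin{thm}\label{thm:introO}\textup{(Theorem \ref{thm:O} and Corollary \ref{c:MP})}
For every symmetric partial permutation matrix $w$, the ideal $I_w$ is the prime ideal of $X_w$.
\end{thm}

Finally, let $M$ be a representation of a Dynkin quiver, and let $\cO_M$ be its orbit in the space of representations. Riedtmann and Zwara \cite{RZ} studied the \emph{rank scheme} $\cC_M$, which is defined by minors and has the same points as $\overline{\cO_M}$. Extending a theorem of Lakshmibai and Magyar \cite{LM}, they proved that $\cC_M$ is reduced in type $A$. The same is conjectured in types $D$ and $E$. In type $D$, Bobi\'nski and Zwara \cite{BZ} proved that $\cC_M$ and $\overline{\cO_M}$ have the same tangent spaces.

\begin{thm}\label{thm:introD}\textup{(Theorem \ref{thm:D})}
Let $M$ be a representation of a Dynkin quiver of type $D$ with any orientation. Then $\cC_M=\overline{\cO_M}$ as schemes.
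\end{thm}

The papers \cite{WY} and \cite{MP3} also contain finer conjectures on Gr\"obner bases. We do not prove these, and we do not treat type $E$.

Our starting point is the paper \cite{CE} of Colarusso and Evens (see also \cite{CE2}). They write an orbit of the Borel subgroup $B_{n-1}$ of $GL(n-1)$ on $\B_n$ as the intersection of two Schubert cells for different Borel subgroups. They then show that the monoid action on orbits is the classical action applied to both cells at once. We view \eqref{eq:WY} in the same way. The group $K$ is the intersection of two parabolic subgroups, and the first two conditions are Schubert conditions for these subgroups. The third is a Schubert condition on the position of a flag relative to its image under $2e-1$. In \cite{CE}, the description of orbit closures is deduced from a theorem of Magyar \cite{Ma}. We show that it can instead be deduced from the compatibility with the monoid action, and that it then holds for schemes.

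Two older ideas enter the deduction. One is Kempf's use of subschemes of a $\mathbb{P}^1$-bundle with equations that are linear along the fibres \cite{Ke}. The other is Brion's method of showing that a sheaf vanishes because its support is stable under all minimal parabolic subgroups, which he used to prove normality \cite{Br1,Br2}. These do not suffice for $O(n)$, where some equations are quadratic along the fibres. We handle such an equation by enlarging the induction to a class of reducible schemes. The passage to quivers uses a form of the Zelevinsky map modelled on those of Kinser and Rajchgot \cite{KR1,KR2}.

The paper is organized in the following way. In Section \ref{s:monoid}, we give a criterion for an intersection of rank conditions to be reduced. We apply it in Section \ref{s:K} to prove Theorem \ref{thm:introK}. Section \ref{s:O} contains the proof of Theorem \ref{thm:introO}, and Section \ref{s:D} the proof of Theorem \ref{thm:introD}.

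\section{Rank Conditions and the Monoid Action}\label{s:monoid}

In this section, we describe how a rank condition behaves along the fibres of a minimal projection of the flag variety, and derive our criterion.

\subsection{Conventions and notation}
We work over $\C$. Closed subsets carry the reduced structure, and $\cI_Z$ is the ideal sheaf of a closed subscheme $Z$. Let $\B=\B_N$ be the variety of flags $0=F_0\subset F_1\subset\dots\subset F_N=\C^N$. We also write $F_j$ for the tautological bundle. For $0<i<N$, let $\pi_i:\B\to\cP_i$ be the $\mathbb{P}^1$-bundle which forgets $F_i$, and let $\cO(-1)=F_i/F_{i-1}$. The monoid action \cite{RS} on closed subsets is
$$
\ms*Y=\pi_i^{-1}(\pi_i(Y)).
$$

For a map $\phi$ of vector bundles, the \emph{condition} $[\rk\phi\le\rho]$ is the subscheme defined by the minors of $\phi$ of size $\rho+1$. We call $\rho$ its \emph{bound}. Some conditions \emph{imply} another if the latter contains their scheme-theoretic intersection. By Laplace expansion, we have:
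\begin{enumerate}
\item[(L)] A condition with bound $\rho$ on a matrix implies the condition with bound $\rho$ on a submatrix, and the condition with bound $\rho+1$ on a matrix with one more row or column.
\end{enumerate}

\subsection{Linear subschemes}

\begin{dfn}
A closed subscheme $Z\subset\B$ is \emph{$i$-linear} if $R^1\pi_{i*}\cI_Z=0$.
\end{dfn}

The fibres of $\pi_i$ are curves, so $R^1\pi_{i*}$ is right exact on coherent sheaves. Hence an intersection of $i$-linear subschemes is $i$-linear. A subscheme pulled back from $\cP_i$ is $i$-linear.

\begin{lem}\label{l:rank}
Let $\phi:\C^N\oplus\cE\to\cE'$ be a map of vector bundles pulled back from $\cP_i$, and let $\phi_j$ be its restriction to $F_j\oplus\cE$.
\begin{enumerate}
\item The condition $[\rk\phi_i\le\rho]$ is $i$-linear.
\item Let $Y$ be closed and irreducible with $\ms*Y=Y$, and let $\rho_j$ be the generic rank of $\phi_j$ on $Y$. Then
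\begin{equation}\label{eq:min}
\rho_i=\min(\rho_{i-1}+1,\ \rho_{i+1}).
\end{equation}
Thus $[\rk\phi_i\le\rho_i]$ is implied by one of the two conditions $[\rk\phi_{i\pm1}\le\rho_{i\pm1}]$.
\end{enumerate}
\end{lem}

\begin{proof}
Locally on $\cP_i$, we have $F_i\cong\cO^{i-1}\oplus\cO(-1)$. The ideal of minors is therefore a quotient of a sum of copies of $\cO$ and $\cO(-1)$, which gives (1). On each fibre of $\pi_i$, the largest value of $\rk\phi_i$ is $\min(\rk\phi_{i-1}+1,\rk\phi_{i+1})$. This gives \eqref{eq:min}, and the last assertion follows from (L).
\end{proof}

Equation \eqref{eq:min} is the classical monoid action on Schubert varieties, written in terms of ranks. It holds for all maps $\phi$ at once, and in this sense the monoid acts diagonally on a list of conditions, as in \cite{CE}.

\begin{lem}\label{l:kempf}
Let $Y$ be a closed subset and $Z$ an $i$-linear subscheme with $Y\subset Z\subset \ms*Y$. Then $\pi_{i*}(\cI_Y/\cI_Z)=0$.
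\end{lem}

\begin{proof}
Since $R^1\pi_{i*}\cI_Z=0$, the map $\cO_{\cP_i}\to\pi_{i*}\cO_Z$ is surjective. So a section of $\pi_{i*}(\cI_Y/\cI_Z)$ is locally the image of a function $f$ on $\cP_i$. This function vanishes on $\pi_i(Y)$. Hence $\pi_i^*f$ lies in $\cI_{\ms*Y}$, which is contained in $\cI_Z$.
\end{proof}

\begin{lem}\label{l:support}
Let $Y\subset Z\subsetneq\B$ be closed subschemes. Suppose that for each $i$, either $Y$ and $Z$ are both pulled back from $\cP_i$, or $\pi_{i*}(\cI_Y/\cI_Z)=0$. Then $Y=Z$.
\end{lem}

\begin{proof}
We claim that the support of $\cN=\cI_Y/\cI_Z$ is a union of fibres of $\pi_i$ for each $i$. In the first case, $\cN$ is a pullback and this is clear. In the second case, suppose that some irreducible component $A$ of the support is not a union of fibres. Then $A$ is finite over an open subset of $\cP_i$ which meets $\pi_i(A)$. The subsheaf of sections of $\cN$ supported in $A$ has support exactly $A$, so its direct image is nonzero. This contradicts $\pi_{i*}\cN=0$ and proves the claim.

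Any two flags are joined by a chain of fibres of the maps $\pi_i$, so the support is empty or equal to $\B$. It is contained in $Z$, so it is empty.
\end{proof}

\begin{thm}\label{thm:criterion}
Let $\mathcal{Y}$ be a set of irreducible closed subsets of $\B$ which is stable under the monoid action. For $Y\in\mathcal{Y}$, let $Z_Y\supset Y$ be a closed subscheme. Suppose that for all $Y$ and $i$:
\begin{enumerate}
\item $Z_Y$ is $i$-linear and $Z_Y\subset Z_{\ms*Y}$;
\item if $\ms*Y=Y$, then $Z_Y$ is pulled back from $\cP_i$;
\item if $Y\ne\B$, then $Z_Y\neq\B$.
\end{enumerate}
Then $Z_Y=Y$ as schemes for all $Y\in\mathcal{Y}$.
\end{thm}

\begin{proof}
We use descending induction on $\dim Y$, and we may assume that $Y\neq\B$. If $\ms*Y\ne Y$, then $Z_Y\subset Z_{\ms*Y}=\ms*Y$, so Lemma \ref{l:kempf} applies. For the other $i$, both $Y$ and $Z_Y$ are pullbacks. Now apply Lemma \ref{l:support}.
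\end{proof}

\begin{exam}\label{ex:CE}
Let $\mathcal{Y}$ consist of the $B_{n-1}$-orbit closures in $\B_n$. Let $E$ run through the subspaces in the two flags used in \cite{CE}, and define $Z_Y$ by bounding the rank of each map $F_j\to\C^n/E$ by its generic rank on $Y$. Hypotheses (1) and (2) follow from Lemma \ref{l:rank}. Hypothesis (3) holds because an orbit is determined by its two Schubert cells \cite[Theorem 1.1]{CE}. Thus each orbit closure is the scheme-theoretic intersection of two Schubert varieties.
\end{exam}

\section{Equations for $GL(p)\times GL(q)$-orbit Closures}\label{s:K}

We now prove Theorem \ref{thm:introK}. In order to include singular matrices, we work with flags in a space which may be larger than $\C^n$.

Let $N\ge n$ and let $\mu:\C^N\to\C^n$ be the projection onto the first $n$ coordinates. Let $H$ be the group of all $h\in GL(N)$ such that $\mu h\in K\mu$. If $N=n$, then $H=K$. For $0\le j\le k\le N$, define maps of bundles on $\B_N$ by
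$$
a_j=e\mu:F_j\to\C^p,\qquad b_j=(1-e)\mu:F_j\to\C^q,
$$
$$
c_{jk}:F_j\oplus F_k\to\C^n,\qquad c_{jk}(x,y)=e\mu x+\mu y.
$$
For an irreducible closed subset $Y\subset\B_N$, let $Z_Y$ be the intersection of the conditions which bound the rank of each of these maps by its generic rank on $Y$. We use one fact about $K$-orbits: when $N=n$, two flags lie in the same $K$-orbit if and only if all these maps have the same ranks at the two flags (see \cite{Ya} and \cite{Wy}).

\begin{thm}\label{thm:K}
Let $Y\subset\B_N$ be closed, irreducible and $H$-stable. Then $Z_Y=Y$ as schemes.
\end{thm}

The map $c_{ii}$ involves $F_i$ twice, so Lemma \ref{l:rank} does not apply to it. We first show that it can be discarded.

\begin{lem}\label{l:essential}
Let $Y\subset \B_N$ be closed and irreducible.
\begin{enumerate}
\item The condition on $c_{jj}$ is implied by those on $a_j$ and $b_j$.
\item Suppose that $D\subset\{0,\dots,N\}$ contains $0$, $N$, and every $i$ with $\ms*Y\ne Y$. Then $Z_Y$ is defined by the conditions all of whose indices lie in $D$.
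\end{enumerate}
\end{lem}

\begin{proof}
We have $c_{jj}(x,y)=a_j(x+y)+b_j(y)$, so $c_{jj}$ is isomorphic to $a_j\oplus b_j$. The generic ranks add, and a nonzero minor of $a_j\oplus b_j$ is a minor of $a_j$ times a minor of $b_j$. This proves (1).

Now consider a condition, not on a map $c_{jj}$, which has an index $i\notin D$. By Lemma \ref{l:rank}(2), it is implied either by the condition with index $i-1$ and bound one less, or by the condition with index $i+1$ and the same bound. In both cases, twice the bound minus the sum of the indices decreases. The process therefore ends, either with all indices in $D$ or at some $c_{jj}$. In the latter case we apply (1) and run the same process for $a_j$ and $b_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
We apply Theorem \ref{thm:criterion} to the set of all such $Y$. By Lemma \ref{l:essential}(1), $Z_Y$ is defined by conditions which involve $F_i$ at most once, so it is $i$-linear. Generic ranks can only increase when $Y$ is replaced by $\ms*Y$. This gives hypothesis (1), and Lemma \ref{l:essential}(2) gives hypothesis (2).

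For hypothesis (3), let $U\subset\B_N$ be the dense open set where all the ranks are maximal. We claim that $U$ is a single $H$-orbit. For $F\in U$, the map $c_{0n}=\mu:F_n\to\C^n$ is an isomorphism. The flags $(\mu F_j)_{j\le n}$ with $F\in U$ lie in one $K$-orbit, by the fact quoted above. Moreover, $F_j=F_n\oplus(F_j\cap\ker\mu)$ for $j\geq n$. Hence two flags in $U$ with the same image are conjugate by an element $h$ with $\mu h=\mu$, and the claim follows. If $Z_Y=\B_N$, then $Y$ meets $U$, and so $Y=\B_N$.
\end{proof}

\begin{cor}\label{c:WY}
For $g\in GL(n)$, the ideal $I_g$ is the prime ideal of $\overline{KgB}$ in the space of $n\times n$ matrices.
\end{cor}

\begin{proof}
Let $N=2n$, and let $\kappa$ send an element of $GL(N)$ to its upper left $n\times n$ block. The map $\kappa$ is smooth and surjective. The irreducible closed set $\kappa^{-1}(\overline{KgB})$ is the preimage of an $H$-stable closed subset $Y\subset\B_N$. Since $g$ is invertible, the conditions of $Z_Y$ with an index equal to $0$ or at least $n$ are vacuous. The others pull back to the conditions \eqref{eq:WY}. By Theorem \ref{thm:K}, the ideal $I_g$ and the ideal of $\overline{KgB}$ have the same pullback under $\kappa$. They are equal because $\kappa$ is faithfully flat.
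\end{proof}

\begin{rem}
It follows that the restriction of $I_g$ to a subvariety $A\subset G$ is radical whenever the multiplication map $K\times A\times B\to G$ is smooth. In particular, the minors give reduced equations on transversal slices, such as the Mars-Springer slices studied by Woo, Wyser and Yong \cite{WWY}.
\end{rem}

\section{Equations for $O(n)$-orbit Closures}\label{s:O}

In this section, we prove Theorem \ref{thm:introO}. Here a condition which involves $F_i$ twice cannot always be discarded. We relax it by one and compare the two schemes. Since the relaxed scheme may be reducible, we first need a larger class of schemes on which the monoid acts.

\subsection{The monoid action on admissible tables}
Give $\C^N$ its standard symmetric form. For an involution $v$ of $\{1,\dots,N\}$, let $r_v(j,k)=\#\{h\le j: v(h)\le k\}$. Let $O_v$ be the set of flags for which the pairing $F_j\times F_k\to\C$ has rank $r_v(j,k)$ for all $j,k$. The sets $O_v$ are the $O(N)$-orbits on $\B$, and
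\begin{equation}\label{eq:Oclosure}
O_u\subset\overline{O_v}\iff r_u\le r_v;
\end{equation}
see \cite{RS} and \cite{BC}.

A \emph{table} is a symmetric function $r:\{0,\dots,N\}^2\to\mathbb{Z}$ such that $r(0,k)=0$, $r(N,k)=k$, and $r(j,k)-r(j-1,k)\in\{0,1\}$. Let $Z(r)$ be the intersection of the conditions $[\rk(F_j\to F_k^*)\le r(j,k)]$, which we call the conditions $(j,k)$.

Define $m_ir$ by applying the rule \eqref{eq:min} to row $i$ of $r$ and then to column $i$. Only this row and column change, and the new entries are
\begin{equation}\label{eq:mi}
\begin{split}
m_ir(i,k)&=\min\bigl(r(i-1,k)+1,\ r(i+1,k)\bigr)\qquad(k\ne i),\\
m_ir(i,i)&=\min\bigl(r(i-1,i-1)+2,\ r(i-1,i+1)+1,\ r(i+1,i+1)\bigr).
\end{split}
\end{equation}
Thus $m_ir$ is a table and $m_ir\ge r$. By (L), $Z(m_ir)$ is defined by the conditions $(j,k)$ of $r$ with $j,k\neq i$, so it is pulled back from $\cP_i$. Each of the two steps takes the rank function of a permutation to that of a permutation. Hence $m_ir_w$ is the table of an involution whenever $w$ is an involution.

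\begin{dfn}\label{d:adm}
A table $r$ is \emph{admissible} if $r=r_w+\delta$, where $w$ is an involution and
\begin{equation}\label{eq:delta}
\delta(j,k)\le\delta(j',k')\quad\text{whenever } j\le j'\le k'\le k.
\end{equation}
\end{dfn}

An admissible table satisfies
\begin{equation}\label{eq:super}
r(j,k)+r(i,i)\ge r(i,j)+r(i,k)\qquad (j,k\geq i).
\end{equation}
Indeed, for $r_w$ the difference of the two sides counts the entries of the matrix $w$ in $(i,j]\times(i,k]$. For $\delta$ and $j\le k$, we have $\delta(j,k)\ge\delta(i,k)$ and $\delta(i,i)\ge\delta(i,j)$.

\begin{lem}\label{l:adm}
If $r$ is admissible, then so is $m_ir$.
\end{lem}

\begin{proof}
Let $r=r_w+\delta$. We show that $\delta'=m_ir-m_ir_w$ satisfies \eqref{eq:delta}. It suffices to compare neighbouring entries. The number $x_k=r_w(i+1,k)-r_w(i-1,k)$ lies in $\{0,1,2\}$ and is nondecreasing in $k$. Writing $\mathbf{1}$ for an indicator function, we obtain from \eqref{eq:mi} and \eqref{eq:delta} that
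\begin{align*}
\delta'(i,k)&=\min\bigl(\delta(i-1,k)+\mathbf{1}_{x_k=0},\ \delta(i+1,k)\bigr)&&(k>i),\\
\delta'(k,i)&=\min\bigl(\delta(k,i+1)+\mathbf{1}_{x_k=2},\ \delta(k,i-1)\bigr)&&(k<i).
\end{align*}
Both expressions lie between $\delta(i-1,k)$ and $\delta(i+1,k)$. The first is nonincreasing in $k$ and the second is nondecreasing.

It remains to show that $\delta'(i,i)\ge\delta'(i,i\pm1)$. Let $\delta_0=\delta(i-1,i+1)$. Then $\delta'(i,i)\geq\delta_0$ by \eqref{eq:mi}. We have $\delta'(i-1,i)=\delta_0$ unless $x_{i-1}=2$. In that case $x_{i+1}=2$, and \eqref{eq:mi} gives
$$
\delta'(i,i)=\min(\delta_0+1,\ \delta(i-1,i-1))=\delta'(i-1,i).
$$
Similarly, $\delta'(i,i+1)=\delta_0$ unless $x_{i+1}=0$. In that case $x_{i-1}=0$, and $\delta'(i,i)=\min(\delta_0+1,\ \delta(i+1,i+1))=\delta'(i,i+1)$.
\end{proof}

\subsection{Corners and quadratic conditions}
We can now state the main result of this section.

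\begin{thm}\label{thm:O}
If $r$ is an admissible table, then $Z(r)$ is reduced. In particular, $Z(r_w)=\overline{O_w}$ as schemes for every involution $w$.
\end{thm}

We say that $i$ is a \emph{corner} of $r$ if $r(i-1,i)=r(i,i)=r(i+1,i)-1$. If $i$ is not a corner, then by (L) the condition $(i,i)$ is implied by one of the conditions $(i\pm1,i)$. If $i$ is a corner, let $r^+$ be the table obtained by adding $1$ to $r(i,i)$. It is admissible if $r$ is. The next proposition describes the new components of $Z(r^+)$.

\begin{prop}\label{p:corner}
Let $i$ be a corner of an admissible table $r$. Let $v$ be an involution such that $r_v$ is maximal subject to $r_v\le r^+$, and suppose that $r_v(i,i)=r(i,i)+1$. Then $v$ fixes $i$ and $i+1$.
\end{prop}

\begin{proof}
Consider the operation which replaces $r(j,k)$ by $r(N-j,N-k)+j+k-N$. It preserves admissibility and the order on tables, takes the corner $i$ to the corner $N-i$, and conjugates $v$ by $h\mapsto N+1-h$. It therefore suffices to show that $v(i+1)=i+1$.

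Since $r_v(i+1,i)\le r(i+1,i)=r_v(i,i)$, we have $v(i+1)>i$. Suppose that $v(i+1)>i+1$. Call a pair $(j,k)$ with $j,k>i$ \emph{free} if the matrix of $v$ has no entry in $(i,j]\times(i,k]$. For a free pair, \eqref{eq:super} gives
\begin{align*}
r_v(j,k)&=r_v(i,j)+r_v(i,k)-r_v(i,i)\\
&\le r(i,j)+r(i,k)-r(i,i)-1\le r(j,k)-1.
\end{align*}
To contradict maximality, it is therefore enough to find an involution $v'$ such that $r_{v'}-r_v$ is the indicator function of a nonempty set of free pairs.

Let $c>i$ be least such that $(c,c)$ is not free. Then $c\ge i+2$ and $i<v(c)\le c$. If $h=v(c)<c$, let $v'$ fix $h$ and $c$ and agree with $v$ elsewhere. Then $r_{v'}-r_v$ is the indicator function of $[h,c)\times[h,c)$, which consists of free pairs.

If $v(c)=c$, choose $h$ with $i<h<c$ and $v(h)>i$ so that $d=v(h)$ is as small as possible. This is possible because $h=i+1$ qualifies, and $d>c$ by the choice of $c$. Let $v'$ fix $h$, exchange $c$ and $d$, and agree with $v$ elsewhere. Then $r_{v'}-r_v$ is the indicator function of the union of $[h,c)\times[h,d)$ and its transpose. These pairs are free by the choice of $d$.
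\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:O}]
We use descending induction on $r$. Let $Z=Z(r)$, let $Y=Z_{\mathrm{red}}$, and let $\cN=\cI_Y/\cI_Z$. We may assume that $Z\ne\B$. We fix $i$, write $\pi=\pi_i$, and check the hypothesis of Lemma \ref{l:support}. If $m_ir=r$, then $Z$ is a pullback, and so is $Y$ because $\pi$ is smooth. Suppose that $m_ir\neq r$. We must show that $\pi_*\cN=0$.

\smallskip
\emph{Case 1: $i$ is not a corner.} The condition $(i,i)$ is redundant, so $Z$ is $i$-linear by Lemma \ref{l:rank}(1). It is contained in $Z(m_ir)$, which is reduced by Lemma \ref{l:adm} and induction. By Lemma \ref{l:kempf}, it suffices to show that every fibre of $\pi$ in $Z(m_ir)$ meets $Z$.

Fix such a fibre. The images of the spaces $F_{i+1}\cap F_k^\perp$ with $k\neq i$ form a chain in the plane $F_{i+1}/F_{i-1}$. Choose $F_i$ so that $F_i/F_{i-1}$ lies in every nonzero member of this chain. If $r_F$ denotes the table of the resulting flag, then for $k\neq i$,
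$$
r_F(i,k)=\max\bigl(r_F(i-1,k),\ r_F(i+1,k)-1\bigr)\le r(i,k).
$$
Hence this flag lies in $Z$.

\smallskip
\emph{Case 2: $i$ is a corner.} Let $\rho=r(i,i)$. The scheme $Z^+=Z(r^+)$ is reduced by induction. Let $E$ be the union of the closures $\overline{O_v}$ with $v$ as in Proposition \ref{p:corner}. By \eqref{eq:Oclosure}, $Z^+=Y\cup E$. Each such $v$ fixes $i$ and $i+1$, so $m_ir_v=r_v$. Hence $E=\pi^{-1}(W)$ for a closed subset $W\subset\cP_i$.

Let $\cJ=\cI_Z/\cI_{Z^+}$ and $\cJ'=\cI_Y/\cI_{Z^+}$, so that $\cN=\cJ'/\cJ$. Since $Z^+=Y\cup E$ is reduced, restriction to $E$ is injective on $\cJ'$. We use this to regard $\cJ\subset\cJ'$ as ideals of $\cO_E$. The ideal $\cJ$ is generated by the minors of size $\rho+1$ of the form on $F_i$, and $\cJ'$ is contained in its radical.

Let $\eta$ be the generic point of a component of $W$. By Proposition \ref{p:corner}, at $\eta$ the pairings $F_{i-1}\times F_{i-1}$ and $F_{i-1}\times F_{i+1}$ have rank $\rho$, and the form on $F_{i+1}$ has rank $\rho+2$. So over the residue field of $\eta$, the space $F_{i+1}$ is the orthogonal sum of $F_{i-1}$ and a nondegenerate plane. On $\pi^{-1}(\eta)$, the ideal $\cJ$ is generated by the quadratic form of this plane, which has distinct roots. Therefore
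\begin{equation}\label{eq:generic}
\cJ=\cJ'\cong\cO(-2)\quad\text{on }\pi^{-1}(\eta).
\end{equation}

Call a coherent sheaf on $W$ \emph{torsion-free} if no nonzero subsheaf vanishes at all the points $\eta$. Since $W$ is reduced, subsheaves of vector bundles are torsion-free. In particular, $\pi_*\cJ'\subset\cO_W$ is zero by \eqref{eq:generic}. Hence $\pi_*\cN$ is a subsheaf of $R^1\pi_*\cJ$. It vanishes at each $\eta$ by \eqref{eq:generic}, so it remains to show that $R^1\pi_*\cJ$ is torsion-free.

Let $\cG=\pi_*(\cJ(2))$. This is a subsheaf of the vector bundle $\pi_*\cO_E(2)$, so it is torsion-free. The generators of $\cJ$ have degree at most $2$ along the fibres, so $\pi^*\cG\otimes\cO(-2)\to\cJ$ is surjective. We obtain a surjection
$$
\cG\otimes R^1\pi_*\cO_E(-2)\longrightarrow R^1\pi_*\cJ.
$$
It is an isomorphism at each $\eta$ by \eqref{eq:generic}. Its source is torsion-free, because $R^1\pi_*\cO_E(-2)$ is a line bundle. Hence it is an isomorphism, and $R^1\pi_*\cJ$ is torsion-free.

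\smallskip
Lemma \ref{l:support} now gives $Z=Y$. The last assertion follows from \eqref{eq:Oclosure}.
\end{proof}

\begin{cor}\label{c:MP}
For a symmetric $n\times n$ partial permutation matrix $w$, the ideal $I_w$ is the prime ideal of $X_w$.
\end{cor}

\begin{proof}
Let $N=2n$, and let $h_1<\dots<h_m$ be the zero rows of $w$. Extend $w$ to the involution $u$ of $\{1,\dots,N\}$ which exchanges each $h_l$ with $n+l$ and fixes the numbers greater than $n+m$. Since $u$ is increasing on $(n,N]$, we have $r_u(j,k)=\min(r_u(n,k)+j-n,\ k)$ for $j>n$. By (L), $Z(r_u)$ is defined by its conditions $(j,k)$ with $j,k\le n$.

Let $\kappa$ send $g\in GL(N)$ to the upper left $n\times n$ block of $g^tg$. This is a smooth surjection onto the space of symmetric matrices, and $\kappa^*I_w$ defines the preimage of $Z(r_u)$ in $GL(N)$. By Theorem \ref{thm:O}, $I_w$ is radical. Finally, $\kappa$ maps the preimage of $O_u$ onto $\{b^twb:b\in B\}$, so the zero set of $I_w$ is the irreducible variety $X_w$.
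\end{proof}

\begin{exam}
Let $(x_{jk})$ be a generic symmetric matrix. For $w=3412$, we have $I_w=(x_{11},x_{12},x_{22})$, and $2$ is a corner. The relaxed table $r_w^+$ gives the ideal $(x_{11},x_{12},x_{13}x_{22})$, which is radical but not prime. Its new component corresponds to $v=4231$, which fixes $2$ and $3$. Admissibility cannot be omitted from Theorem \ref{thm:O}. For $N=3$, the table with $r(1,1)=0$ and $r(1,2)=r(2,2)=1$ violates \eqref{eq:super} and gives the ideal $(x_{11},x_{12}^2)$.
\end{exam}

\section{Quivers of Type $D$ and Rank Schemes}\label{s:D}

We now deduce Theorem \ref{thm:introD} from Theorem \ref{thm:K}. We reduce to an alternating orientation, and then embed the space of representations in a transversal slice to a $K$-orbit.

\subsection{Background on rank schemes}
Let $\Gamma$ be a quiver and let $\Rep(\Gamma,d)$ be its space of representations with dimension vector $d$. A \emph{path matrix} $\phi$ has rows and columns labelled by vertices, with repetitions allowed. Its entry in a row labelled $y$ and a column labelled $x$ is a linear combination of paths from $x$ to $y$, possibly of length zero. A representation $X$ gives a block matrix $\phi(X)$. The \emph{rank scheme} $\cC_M\subset\Rep(\Gamma,d)$ of \cite{RZ} is the intersection of the conditions $[\rk\phi(X)\le\rk\phi(M)]$ over all $\phi$. Clearly $\overline{\cO_M}\subset\cC_M$.

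\begin{thm}\label{thm:D}
If $\Gamma$ is a Dynkin quiver of type $D$, then $\cC_M=\overline{\cO_M}$ as schemes for every representation $M$ of $\Gamma$.
\end{thm}

We label the two short arms of $\Gamma$ by $+$ and $-$, and the other vertices by $1,\dots,m$, starting at the branch vertex. We call $\Gamma$ \emph{alternating} if the odd vertices are sinks and all the other vertices are sources.

\begin{lem}\label{l:alternating}
It suffices to prove Theorem \ref{thm:D} for alternating quivers.
\end{lem}

\begin{proof}
Let $\Phi:\Rep(\Gamma,d)\to\Rep(\Gamma',d')$ be a map such that the arrows of $\Phi(X)$ are path matrices evaluated at $X$. Then $\Phi$ maps the scheme $\cC_M$ into $\cC_{\Phi(M)}$. Suppose that there are an open set $U$ containing the image of $\Phi$ and a morphism $\Psi:U\to\Rep(\Gamma,d)$ such that $\Psi\Phi=\mathrm{id}$ and $\Psi(U\cap\cO_{\Phi(M)})\subset\cO_M$. If the theorem holds for $\Phi(M)$, then $\Psi\Phi$ maps $\cC_M$ into $\overline{\cO_M}$, so the theorem holds for $M$. We apply this observation twice.

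First, we make both short arms point towards the branch vertex. If both point away from it, we transpose all matrices. Otherwise, suppose that the arms are $X_+\xrightarrow{f}X_1\xrightarrow{g}X_-$. Replace them by a new branch vertex with space $X_1\oplus X_-$ and three arrows into it,
$$
\iota=\begin{pmatrix}1\\0\end{pmatrix},\qquad \alpha=\begin{pmatrix}f\\0\end{pmatrix},\qquad \beta=\begin{pmatrix}1\\-g\end{pmatrix}.
$$
Their sources are the old vertex $1$, the vertex $+$, and a new short arm with space $X_1$. This defines $\Phi$. Let $U$ be the set where the upper blocks $\iota_1$ and $\beta_1$ are invertible, and define $\Psi$ by $f=\iota_1^{-1}\alpha_1$ and $g=\iota_2-\beta_2\beta_1^{-1}\iota_1$. Then $g$ is the composite of $\iota$ with the projection to the cokernel of $\beta$. On $\cO_{\Phi(M)}$, the image of $\alpha$ lies in that of $\iota$, so $\alpha=\iota f$. Hence $\Psi$ has the required properties.

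Second, we make the long arm alternate by inserting identity arrows. Here $U$ is the set where the inserted arrows are invertible, and $\Psi$ contracts them.
\end{proof}

\subsection{A slice in a partial flag variety}
Let $\Gamma$ be alternating, and fix vector spaces $X_\pm,X_1,\dots,X_m$ of dimensions given by $d$. Let $X_0=X_+\oplus X_-$, and let $X_{-j}$ be a copy of $X_j$ for $1\le j\le m$. Put
$$
S=\bigoplus_{j\text{ even}}X_j,\qquad T=\bigoplus_{j\text{ odd}}X_j,\qquad V=S\oplus T,
$$
where $-m\le j\le m$. A subscript on $S$ or $T$ restricts the range of $j$. Let $\epsilon$ be the involution of $V$ which exchanges $X_j$ and $X_{-j}$ for $j\neq0$ and acts by $\pm1$ on $X_\pm$. Let $\theta$ be equal to $\epsilon$ on $S$ and to $-\epsilon$ on $T$. We apply Section \ref{s:K} with $N=n=\dim V$ and $e=(1+\theta)/2$, so that $K$ is the centralizer of $\theta$.

Let $\Sigma$ be the space of maps $\psi:S\to T$ which commute with $\epsilon$, or equivalently anticommute with $\theta$. Let $\Sigma_0\subset\Sigma$ be the subspace where the blocks $\psi_{ts}:X_s\to X_t$ vanish for $|s-t|>1$. The blocks with $t>0$ identify $\Sigma_0$ with $\Rep(\Gamma,d)$. For $\psi\in\Sigma$, let $F(\psi)$ be the partial flag with members
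\begin{equation}\label{eq:members}
(1+\psi)S'+T',\qquad (S',T')=(S_{\le j},0)\ \text{ or }\ (S,T_{>j}),\quad j\in\mathbb{Z}.
\end{equation}
This defines a morphism $F$ from $\Sigma$ to a partial flag variety $\mathcal{F}$ of $V$.

\begin{lem}\label{l:smooth}
The map $K\times\Sigma\to\mathcal{F}$ given by $(k,\psi)\mapsto kF(\psi)$ is smooth.
\end{lem}

\begin{proof}
Let $\mathfrak{k}$ be the Lie algebra of $K$, and let $\mathfrak{p}\subset\End(V)$ be the stabilizer of $F(0)$. The space $\mathfrak{k}+\mathfrak{p}$ contains $\mathfrak{p}+\theta\mathfrak{p}\theta$. Since $\theta$ reverses the order of the summands $X_j$, it therefore contains $\End(S)$, $\End(T)$ and $\Hom(T,S)$. Also $\Hom(S,T)\subset\mathfrak{k}+\Sigma$. Hence the differential is surjective at $(1,0)$.

The set of $\psi$ such that the map is smooth along $K\times\{\psi\}$ is thus an open neighbourhood of $0$. It is stable under nonzero scalars, because the element of $K$ acting by $1$ on $S$ and by $\lambda$ on $T$ takes $F(\psi)$ to $F(\lambda\psi)$. So it is all of $\Sigma$.
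\end{proof}

\begin{lem}\label{l:fibre}
Let $M\in\Sigma_0$ and $\psi\in\Sigma$. If $F(\psi)\in K\cdot F(M)$, then $\psi\in\cO_M$.
\end{lem}

\begin{proof}
Let $F'$ and $F''$ be members of $F(\psi)$, given by $(S',T')$ and $(S'',T'')$ as in \eqref{eq:members}. Projection to $S$ maps $\theta F'\cap F''$ onto the kernel of
$$
\psi:\theta S'\cap S''\longrightarrow T/(\theta T'+T''),
$$
and the kernel of this projection is $\theta T'\cap T''$. If $F'=F''$, the projection commutes with $\theta$. So the $K$-orbit of $F(\psi)$ determines the rank of each displayed map and, when $F'=F''$, the trace of $\theta$ on its kernel. These maps are obtained from $\psi$ by deleting either the rows or the columns of index greater than some $j$, and either the rows or the columns of index less than some $i$.

In particular, the maps $S_{\le j}\to T_{\ge j+2}$ and $S_{\ge j+2}\to T_{\le j}$ vanish for $\psi$, as they do for $M$. Hence $\psi\in\Sigma_0$. Let $X$ be the corresponding representation of $\Gamma$. For an interval $J=[i,j]$, let $\psi_J:S_J\to T_J$ be the corresponding submatrix. Up to zero rows and columns, it is one of the maps above: delete columns beyond an odd endpoint and rows beyond an even one. It therefore suffices to show that $X$ is determined up to isomorphism by the ranks of the $\psi_J$ and the traces $\tau_j$ of $\theta$ on $\ker\psi_{[-j,j]}$ for $0\le j\le m$.

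The blocks of $\psi$ form a representation $\widehat X$ of a quiver of type $A$ with vertices $-m,\dots,m$. It is a direct sum of interval modules, and the module with support $I$ contributes $\lfloor|I\cap J|/2\rfloor$ to $\rk\psi_J$. Hence for $i<j$, the number
$$
\rk\psi_{[i,j]}-\rk\psi_{[i+1,j]}-\rk\psi_{[i,j-1]}+\rk\psi_{[i+1,j-1]}
$$
is $(-1)^{j-i+1}$ times the number of summands whose support contains $[i,j]$. Together with $d$, these numbers determine $\widehat X$.

Let $\sigma X$ be obtained from $X$ by exchanging the vertices $+$ and $-$. From $\widehat X$, form the representation of $\Gamma$ with the space $X_j\oplus X_{-j}$ at the vertex $j$, the space $X_0$ at each vertex $\pm$, and the maps $(\psi_{1,0},\pm\psi_{-1,0})$ on the short arms. Splitting $X_j\oplus X_{-j}$ into its diagonal and antidiagonal shows that this representation is $X\oplus\sigma X$. So $X\oplus\sigma X$ is determined.

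By Gabriel's theorem, every indecomposable representation of $\Gamma$ is fixed by $\sigma$ up to isomorphism, except for the representations $L_k^\pm$ with $0\le k\le m$. Here $L_k^\pm$ has one-dimensional spaces at $\pm,1,\dots,k$ and is zero elsewhere. It remains to determine the difference $\nu_k$ between the multiplicities of $L_k^+$ and $L_k^-$ in $X$. The trace $\tau_j$ is additive on direct sums. It changes sign under $\sigma$, as one sees by multiplying the spaces $X_l$ with $l<0$ by $-1$. For $L_k^+$, it is $1$ if $\min(j,k)$ is even and $0$ otherwise. Hence
$$
\tau_0=\sum_k\nu_k,\qquad \tau_j-\tau_{j-1}=(-1)^j\sum_{k\ge j}\nu_k\quad(1\le j\le m),
$$
and these equations determine the $\nu_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
By Lemma \ref{l:alternating}, we may assume that $\Gamma$ is alternating. Let $Y\subset\mathcal{F}$ be the closure of $K\cdot F(M)$. By Lemma \ref{l:smooth}, the scheme $F^{-1}(Y)$ is reduced and is the closure of $F^{-1}(K\cdot F(M))$. By Lemma \ref{l:fibre}, it is contained in $\overline{\cO_M}$.

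Apply Theorem \ref{thm:K} and Lemma \ref{l:essential}(2) to the preimage of $Y$ in the full flag variety. By faithful flatness, $Y$ is defined as a scheme by the conditions on $a_j$, $b_j$ and $c_{jk}$ which involve only members of the partial flag, with bounds given by the ranks at $F(M)$. By \eqref{eq:members}, these maps restrict on $\Sigma_0$ to path matrices. Hence
$$
\overline{\cO_M}\subset\cC_M\subset F^{-1}(Y)\subset\overline{\cO_M}
$$
as schemes.
\end{proof}

\begin{exam}
We end by making Theorem \ref{thm:D} explicit for three linear maps $f,g,h$ with a common target. A path matrix is a map between projective modules. Up to isomorphism, it is a direct sum of identity maps, zero maps, and minimal presentations of nonprojective indecomposable modules. As in Lemma \ref{l:essential}(1), the conditions on these presentations imply all the others. For $D_4$ there are eight of them:
$$
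f,\quad g,\quad h,\quad (f\ \ g),\quad (f\ \ h),\quad (g\ \ h),\quad (f\ \ g\ \ h),\quad \begin{pmatrix}f&0&h\\0&g&h\end{pmatrix}.
$$
The prime ideal of any orbit closure is generated by the minors of these eight matrices of size one more than their ranks on the orbit.
\end{exam}

\end{document}
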